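\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sv}{\mathsf v}
\newcommand{\sD}{\mathsf D}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\llcorner}
\newcommand{\coh}{\mathrm{coh}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}
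\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Activation energy for dislocations in nanowires]{An atomistic derivation of the activation energy for dislocations in nanowire heterostructures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nanowire made of two crystals with a small lattice misfit $f$ can relax by forming dislocations, but it has to cross an energy barrier to do so. We compute this barrier to leading order in a three-dimensional frame-indifferent atomistic model without reference configuration, in which dislocations, grains, cracks, and voids are all allowed. Relaxation becomes favourable at the radius $\kappa_c|\log f|/f$. Beyond this radius the activation energy is of order $|\log f|^2/f$, and its coefficient is a min-max value, over dislocation networks, of the line tension minus the work of the misfit stress.
\end{abstract}
\maketitle

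{\small\noindent{\bf Keywords:} Discrete to continuum, Geometric rigidity, Dislocations, Nucleation, Min-max, Heterostructures.

\noindent{\bf 2020 MSC:} 74B20, 74E15, 74N05, 49J35, 49Q15.}

\section*{Introduction}

A nanowire heterostructure joins two crystals whose lattice constants differ by a small relative amount $f$, the misfit. A thin wire absorbs the misfit elastically and stays coherent, while a thick one lowers its energy by forming dislocations. Two quantities decide whether dislocations appear. One is the critical radius, at which the coherent state stops being optimal \cite{EGCS,Glas}. The other is the activation energy needed to leave the coherent state, which can keep a crystal coherent beyond its critical size \cite{MBM,BF}. In the physical literature these are estimated by prescribing the shape of a dislocation, or computed numerically along selected paths \cite{Tr}.

The purpose of this paper is to derive both quantities from an atomistic model. Our starting point is the work of Lazzaroni, Palombaro, and Schl\"omerkemper \cite{LPS}, continued in \cite{LPS2,ALP}. For a three-dimensional wire of thickness $k$ they show that a defect-free junction costs $k^3$, whereas a suitably dislocated one costs $k^2$. They leave the threshold open. They also point out that neighbours should be determined in the deformed configuration; in their model the bonds, and hence the dislocations, are fixed in advance, so that nucleation cannot be described.

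Continuum counterparts are studied in \cite{MP,FPP}. In two dimensions, Corica and Spadaro \cite{CS} have obtained the scaling $f|\log f|$ of the interfacial energy without prescribing the defects. In three dimensions, line-tension energies have been derived from linear elasticity \cite{CGO}, nonlinear elasticity \cite{GMS}, and harmonic lattices \cite{CGO2}, assuming that the dislocations are dilute. Such assumptions were removed for straight parallel dislocations in \cite{Gin} and for a single slip plane in \cite{CGM}. These results do not determine barriers. A barrier is an infimum over all paths, along which lines may collide and other defects may form.

In our model, introduced in Section~\ref{sec:set}, a configuration is a finite set of atoms, and each atom interacts with those that happen to be close to it. Reference-free models in this spirit were proposed in \cite{LM,LW}. A path adds or removes one atom at a time. Our main result, Theorem~\ref{thm:main}, concerns wires of thickness $k\sim\kappa|\log f|/f$ as $f\to0$. It states that relaxation is favourable for $\kappa>\kappa_c$ and not for $\kappa<\kappa_c$, and that for all but countably many $\kappa>\kappa_c$ the activation energy is
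\[
\Delta_k=\big(\kappa\,\cB(\kappa)+o(1)\big)\frac{|\log f|^2}{f},
\qquad
\cB(\kappa)=\inf_{\text{paths}}\ \max_{\mu\,\in\,\text{path}}\big(\Psi(\mu)-\kappa W(\mu)\big).
\]
Here $\mu$ is a dislocation network, $\Psi$ is its line tension, $W$ is the work of the misfit stress, and $\kappa_c^{-1}=\sup W/\Psi$; the paths are specified in \eqref{eq:B}. For graded wires, $\kappa\cB(\kappa)$ tends to an isoperimetric constant as $\kappa\to\infty$ (Proposition~\ref{prop:B}). This is the law of classical nucleation theory, with the critical loop replaced by an optimal network. To our knowledge it had not been derived from a particle model before.

The proof has three parts. In Section~\ref{sec:cost} we prove a rigidity estimate that recovers a lattice orientation and a dislocation measure from an arbitrary set of atoms; estimates of this kind for continuum models with defects go back to \cite{LL}. In Section~\ref{sec:low} we average a concave function of the Burgers vector over all square circuits of a given size. The average is monotone in the size, and where it is almost constant the dislocations look like isolated straight lines. The selection of good scales by a monotone quantity is taken from \cite{CGM}, and the use of an entropy is inspired by \cite{HS}. In Section~\ref{sec:up} we build atomistic paths, adapting the interpolation technique of Almgren and Pitts \cite{Pitts}; see \cite{Dey,PPS} for comparisons of min-max values in phase-field theories. The scope of the result is discussed in Section~\ref{sec:rem}.

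\section{Setting of the model}\label{sec:set}

The wire occupies the region $k\Om$, where $\Om\subset\R^3$ is a smooth bounded convex open set containing the origin, for instance a long cylinder with rounded ends. Its natural lattice spacing at $x$ is proportional to $1+f\,m(x/k)$. The composition $m\colon\Om\to\R$ is bounded, does not agree a.e.\ with an affine function, and satisfies
\begin{equation}\label{eq:m}
\int_\Om\osc_{B_r(x)\cap\Om}m\,dx\le Cr\qquad\text{for all }r>0 .
\end{equation}
The abrupt junction of \cite{LPS} corresponds to the indicator of $\{x_1>0\}$. Core--shell and graded wires are also covered. Throughout the paper $k\to\infty$,
\[
L:=\log k,\qquad kf/L\to\kappa\in(0,\infty).
\]
The letters $c,C$ denote positive constants independent of $k$ and of the configuration.

\subsection{Admissible configurations and interaction energy}

Let $\Lambda$ be a Bravais lattice with basis $v_1,v_2,v_3$ and unit cell of volume one, and let $G:=\{g\in O(3)\colon g\Lambda=\Lambda\}$. Fix a range $\varrho>2\max|v_i|$ which is not the length of a lattice vector. A \emph{cluster} is a finite subset of $B_\varrho\setminus\{0\}$. The perfect cluster is $\cN:=\Lambda\cap B_\varrho\setminus\{0\}$, and for $w\in(\R^3)^{\cN}$ we write $\cN+w:=\{a+w_a\colon a\in\cN\}$. We set
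\[
\mathrm d(\cC):=\inf\{|w|\colon R\,\cC=\cN+w,\ R\in SO(3)\}
\]
if $\#\cC=\#\cN$, and $\mathrm d(\cC):=\infty$ otherwise. The site energy $V$, defined on clusters with values in $[0,\infty]$, is assumed to satisfy:
\begin{enumerate}
\item[(V1)] $V(R\,\cC)=V(\cC)$ for every $R\in SO(3)$;
\item[(V2)] $V(\cN)=0$, and $w\mapsto V(\cN+w)$ is of class $C^3$ near $0$;
\item[(V3)] $V\ge c\min\{1,\mathrm d^2\}$;
\item[(V4)] $V$ is bounded on the clusters $\cC$ such that the points of $\cC\cup\{0\}$ have mutual distances at least $\frac12\min_{\cN}|a|$.
\end{enumerate}
For example, one may join all pairs of points of $\cC\cup\{0\}$ by harmonic springs that are at rest in $\cN\cup\{0\}$ when $\mathrm d(\cC)$ is small, and set $V=1$ otherwise.

Let $\mathfrak q$ be the quadratic part of $w\mapsto V(\cN+w)$. For a matrix $A$ we write $A\cN:=(Aa)_{a\in\cN}$ and $\cQ(A):=\mathfrak q(A\cN)=\frac12\C A:A$. This form depends only on $\sym A$ and is positive definite on symmetric matrices. Its Legendre transform on symmetric matrices is $\cQ^*$.

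The energy of a finite set $X\subset\R^3$ is
\[
E_k(X):=\sum_{x\in X\cap k\Om}V(\cC_x),\qquad
\cC_x:=\frac{X-x}{1+f\,m(x/k)}\cap B_\varrho\setminus\{0\}.
\]
Atoms outside $k\Om$ carry no energy and can be placed freely. Thus the boundary is traction free and has no surface tension.

To fix the growth direction, we call $X$ \emph{admissible} if at least $\frac12|k\Om|$ atoms in $k\Om$ have $\cC_x=\cN+w$ with $|w|\le k^{-1/2}$. An admissible $X$ is \emph{coherent} if $\mathrm d(\cC_x)\le d_0$ for all its atoms in $k\Om$, where $d_0$ is the small constant of Lemma~\ref{lem:chart}. We denote by $E_k^{\coh}$ the infimum of $E_k$ over coherent configurations.

A \emph{path} is a finite sequence of admissible configurations, each obtained from the previous one by adding or removing one atom. The \emph{activation energy} is
\begin{equation}\label{eq:Delta}
\Delta_k:=\inf\Big\{\max_jE_k(X_j)\colon X_0\text{ coherent},\ E_k(X_n)\le E_k^{\coh}-kL\Big\}-E_k^{\coh},
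\end{equation}
where the infimum is over paths $X_0,\dots,X_n$ and $\inf\emptyset=\infty$. The quantity $kL$ is the order of the energy of one dislocation crossing the wire.

\subsection{Dislocation networks and line tension}

Divergence and curl act on rows. Let $u^0$ minimise $\int_\Om\cQ(\nabla u-mI)$, let $\cE_0$ be the minimum, and let $\sigma^0:=\C(\nabla u^0-mI)$ be the misfit stress, extended by zero to $\R^3$. It is divergence free in $\R^3$, and it is nonzero because $m$ is not affine. By \eqref{eq:m} and elliptic regularity, $\nabla u^0$ and $\sigma^0$ belong to $H^{1/4}$ and to $L^p$ for all $p<\infty$.

On bounded convex sets, div and curl have right inverses that gain one derivative and preserve supports, under the natural compatibility conditions \cite{CM}. Hence $\sigma^0=-\curl\Phi$ for some $\Phi\in C^{0,1/2}(\R^3;\R^{3\times3})$ vanishing outside $\Om$.

A \emph{chain} is a measure $\mu=\sum_ib_i\otimes t_i\,\cH^1\res\ell_i$, where the $\ell_i$ are finitely many non-overlapping segments with unit tangents $t_i$, and $b_i\in\Lambda$. It is a \emph{cycle} in an open set if it is divergence free there, and a \emph{network} if it is a cycle in $\R^3$. A \emph{surface} is a polyhedral $2$-chain $S$ with coefficients in $\Lambda$; its boundary is $\partial S$ and its mass measure is $|S|$.

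The elastic field of a network, which solves $\curl\beta_\mu=\mu$ and $\dv\C\beta_\mu=0$, is the convolution of $\mu$ with a smooth $(-2)$-homogeneous kernel. The field $\beta_{b,t}$ of a straight line is $(-1)$-homogeneous, and the line tension $\psi(b,t)$ is the integral of $\cQ(\beta_{b,t})$ over a unit circle around the line. The function $\psi$ is continuous, quadratic in $b$, and comparable to $|b|^2$; see \cite{CGO} for these facts. We set
\[
\Psi(\mu;U):=\sum_i\psi(b_i,t_i)\cH^1(\ell_i\cap U),\qquad
\Psi(\mu):=\Psi(\mu;\overline\Om),
\]
\[
W(\mu):=\int\Phi:d\mu=-\int_\Om\sigma^0:\beta_\mu,\qquad
\cI_\kappa:=\Psi-\kappa W .
\]

Let $\|\mu\|_{*,U}:=\sup\{\int\phi:d\mu\colon\phi\in C^1_c(U),\ |\nabla\phi|\le1\}$. A \emph{$\delta$-sweep} is a sequence of networks $\mu_0=0,\mu_1,\dots,\mu_n$ with $\|\mu_{j+1}-\mu_j\|_{*,\Om}\le\delta$. We define
\begin{equation}\label{eq:B}
\cB(\kappa):=\sup_{w,\delta>0}\ \inf\Big\{\max_j\cI_\kappa(\mu_j)\colon(\mu_j)\text{ a $\delta$-sweep with }W(\mu_n)\ge w\Big\},
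\qquad
\frac1{\kappa_c}:=\sup_{\Psi(\mu)>0}\frac{W(\mu)}{\Psi(\mu)} .
\end{equation}

\section{The minimum cost of a transition}\label{sec:cost}

\subsection{Discrete rigidity}

In this subsection $X$ is admissible and $E_k(X)\le kL^3$. We set
\[
\alpha:=L^{-4},\qquad\omega:=L^{-8},\qquad\Om_j:=(1-j\omega)\Om\quad(j>0).
\]
For a cube $q$ of the unit grid meeting $k\Om_{1/2}$ let
\[
\sv_q:=f^2+\sum_{x\in X,\ \dist(x,q)<\varrho_1}\min\{1,\mathrm d(\cC_x)^2\},
\]
where $\varrho_1$ is a large constant. We regard $\sv$ as a piecewise constant function. By (V3), $\int\sv\le CkL^3$.

\begin{lemma}\label{lem:chart}
If $\varrho_1$ is large and $d_0$ is small, the following holds whenever $\mathrm d(\cC_x)\le d_0$ for all atoms within $\varrho_1$ of $q$. Either no atom lies within $\varrho_1/2$ of $q$, and we call $q$ empty. Or, within $3\varrho_1/4$ of $q$, the set $X$ coincides with a set $\{x_p\}_{p\in\Lambda}$ such that $|x_p-Jp|\le C\sqrt{\sv_q}$ for an isometry $J$, and we call $q$ crystalline. The labelling is unique up to maps $p\mapsto gp+p_0$ with $g\in G$, $p_0\in\Lambda$.
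\end{lemma}

\begin{proof}
Let $\delta$ bound $f$ and the values of $\mathrm d$ involved. After a rotation, assume that $\cC_x$ is $\delta$-close to $\cN$, and let $x'$ be the atom near $x\pm v_i$. Since $|v_j\pm v_i|<\varrho$, the cluster $\cC_{x'}$ contains points $C\delta$-close to $v_1,v_2,v_3$. It is also close to a rotated copy $R\cN$, so $|Ra_j-v_j|\le C\delta$ for some $a_j\in\cN$. Only finitely many Gram matrices can occur, so $(a_j)$ and $(v_j)$ have the same one. Hence $R$ is $C\delta$-close to $G$, and $\cC_{x'}$ is $C\delta$-close to $\cN$.

A bounded number of such steps fills the region with a perturbed lattice. There are no further atoms, because every point is within $3\varrho/4$ of a lattice point. Uniqueness follows from the same argument with Gram matrices.
\end{proof}

Two touching cubes to which the lemma applies are of the same type. Let $\chi\ge0$ be a radial mollification of $1_{\mathcal V}*1_{\mathcal V}$, where $\mathcal V$ is the Voronoi cell of $\Lambda$. It is $G$-invariant, and $\sum_p\chi(z-p)(1,p)=(1,z)$. Near a crystalline cube we use the quasi-interpolant (cf.\ \cite{OT})
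\[
Y(z):=\sum_p\chi(z-p)\,x_p ,
\]
and call $\theta:=Y^{-1}$ a \emph{chart}. Charts are unique up to $\theta\mapsto g\theta+p_0$, and
\begin{equation}\label{eq:chart}
\dist(\nabla\theta,O(3))+|\nabla^2\theta|\le C\sqrt{\sv}.
\end{equation}

A dyadic cube $Q$ of side $s\ge1$ is \emph{light} if $\int_{200Q}\sv\le\alpha^3s$. A light cube may contain defects, but it still has an orientation.

\begin{lemma}\label{lem:light}
Every light cube $Q$ can be assigned either the label ``empty'' or a matrix $R_Q\in O(3)$, with the following properties. If two light cubes touch or intersect and their sides lie in $[s,2s]$, then both are empty or $\dist(R_Q,GR_{Q'})\le C\alpha/s$. If $s=1$ and $Q$ is not empty, then $|\nabla\theta-R_Q|\le C\alpha$ on $Q$ for a suitable chart.
\end{lemma}

\begin{proof}
At most $\alpha s$ unit cubes in $200Q$ have $\sv>\alpha^2$. By merging, we cover them with disjoint closed balls $D_i$ whose radii satisfy $\sum r_i\le C\alpha s$. Choose a ball concentric with $Q$, of radius between $50s$ and $90s$, whose boundary misses the $D_i$. Removing the $D_i$ from it leaves a simply connected set $U$. Either $U$ is empty of atoms, and $Q$ is labelled empty, or the charts glue to a map $\theta\colon U\to\R^3$.

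Let $B$ be the concentric ball of radius $10s$. We claim that
\begin{equation}\label{eq:iso}
\big||\theta(x)-\theta(y)|-|x-y|\big|\le\alpha
\end{equation}
for all but a fraction $C\alpha^{1/2}$ of the pairs $(x,y)\in B\times B$.

The segment $[x,y]$ meets $\bigcup D_i$ for a fraction at most $C\sum r_i^2/s^2\le C\alpha^2$ of the pairs. For the others, $|\theta(x)-\theta(y)|\le|x-y|+C\int_{[x,y]}\sqrt\sv$. The mean of the last integral is at most $Cs(s^{-3}\int_{200Q}\sv)^{1/2}\le C\alpha^{3/2}$. This gives one half of \eqref{eq:iso}.

For the other half, let $|\xi|<30s$ and follow the flow of $(\nabla\theta)^{-1}\xi$ from $x\in B\cap U$ for unit time. Along it $\theta$ moves with constant velocity $\xi$. The flow is injective, with Jacobian $1+O(\alpha)$ and speed at most $(1+C\sqrt\sv)|\xi|$. The points whose trajectory hits $\partial D_i$ have measure at most $Csr_i^2$. As before, for all but a fraction $C\alpha^{1/2}$ of the pairs $(x,\xi)$ the endpoint $y$ exists and
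\[
|x-y|\le|\xi|+\alpha=|\theta(y)-\theta(x)|+\alpha .
\]
For fixed $x$, the map $\xi\mapsto y$ is injective, has Jacobian $1+O(\alpha)$, and takes values in the ball of radius $(1+C\alpha)30s$ about $x$. So these endpoints cover all but a fraction $C\alpha^{1/2}$ of $B$, on average in $x$. The claim follows.

Choose four points near the vertices of a regular tetrahedron of size $s$, such that \eqref{eq:iso} holds among them, and between each of them and all but a fraction $C\alpha^{1/2}$ of $B$. A point depends in a Lipschitz way on its distances to these four. Hence there is an isometry $J_Q$ with $|\theta-J_Q|\le C\alpha$ on all but a fraction $C\alpha^{1/2}$ of $B$. Let $R_Q$ be its linear part.

Given two cubes as in the statement, merge the two families of balls. Their complement in a suitable common ball of radius comparable to $s$ is connected. On it the two maps $\theta$ differ by a fixed lattice symmetry, and comparing the isometries gives the estimate. The assertion for $s=1$ follows from \eqref{eq:chart}.
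\end{proof}

We now pass to continuum fields on the rescaled domain. We use the rigidity estimate of Conti and Garroni \cite{CG}, which extends that of Friesecke, James, and M\"uller \cite{FJM}: on a bounded connected Lipschitz domain $D\subset\R^3$, for every field $A$ there is $R\in SO(3)$ with
\begin{equation}\label{eq:CG}
\|A-R\|_{L^{3/2}(D)}\le C\|\dist(A,SO(3))\|_{L^{3/2}(D)}+C|\curl A|(D),
\end{equation}
where $C$ is invariant under dilations of $D$.

\begin{proposition}\label{prop:field}
There is $P=L^{C_0}$, with $C_0\ge9$, such that for large $k$ every admissible $X$ with $E_k(X)\le kL^3$ determines a field $\beta$, a symmetric field $e$, a cycle $T_X=\curl\beta$, and a measure $\fm\ge|T_X|$ on $\Om_2$, with $\fm(\Om_2)\le P$ and the following properties.
\begin{enumerate}
\item[(a)] $\int_{\Om_2}\cQ(e-kfmI)\le E_k(X)/k+o(1)$.
\item[(b)] Let $(D,D')$ be either $(2Q,Q)$, for a cube $Q$ of side $s$ with $2Q\subset\Om_2$, or $(\Om_2,\Om_3)$, with $s=1$. If $\fm(D)\le Ms$ and $1\le M\le\alpha ks$, there is $R\in SO(3)$ with $|R-I|\le C\alpha$ such that
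\[
\Big|\int\tau:(e-R\beta)\Big|\le CM^{3/2}(ks)^{-1/2}s^2\big(\|\tau\|_\infty+s\|\nabla\tau\|_\infty\big)
\]
for all symmetric divergence-free $\tau\in C^1_c(D')$.
\item[(c)] $\|T_X-T_{X'}\|_{*,\Om_2}\le k^{-1/3}$ if $X$ and $X'$ differ by one atom, and $\|T_X\|_{*,\Om_2}\le k^{-1/3}$ if $X$ is coherent.
\end{enumerate}
\end{proposition}

\begin{proof}
We work in atomic units. At the end we replace $\beta$ and $e$ by $k\beta(k\,\cdot)$ and $ke(k\,\cdot)$, and rescale $\fm$ as a length.

\emph{Step 1: the exceptional set.} Let $s_0$ be a dyadic number comparable to $\omega k$ such that $200Q\subset k\Om_{1/2}$ for all cubes of side $s_0$ meeting $k\Om_1$. For a light unit cube $q$, let $Q(q)$ be its largest dyadic ancestor of side at most $s_0$ such that all dyadic cubes between $q$ and $Q(q)$ are light. On $q$ set $h:=\min\{1,\dist(R_{Q(q)},G)\}$. Set $h:=1$ if $q$ is empty or not light.

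Let $q,q'$ be adjacent light cubes with $Q(q)\ne Q(q')$, and let $Q(q)$ have the smaller side, $s$. Then their common face lies on $\partial Q(q)$. Summing Lemma~\ref{lem:light} along the ancestors of $q'$, we see that $h$ jumps there by at most $C\alpha/s$. Moreover, either $s=s_0$ or the parent of $Q(q)$ is not light. There are at most $CkL^3/(\alpha^3s)$ non-light cubes of side $s$, and at most $CL$ scales. Hence
\[
|Dh|(k\Om_1)\le CkL^4\alpha^{-3}+Ck\omega^{-2}.
\]

The same summation gives $|h-\min\{1,\dist(\nabla\theta,G)\}|\le C\alpha$ on light crystalline unit cubes. By admissibility, $h\le C_1\alpha$ on a fixed fraction of $k\Om_1$. By the coarea formula there is a level in $(C_1\alpha,2C_1\alpha)$ whose superlevel set $Z$, a union of unit cubes, satisfies
\begin{equation}\label{eq:Z}
\cH^2(\partial Z\cap k\Om_1)\le kL^C,\qquad|Z\cap k\Om_1|\le k^{3/2}L^C .
\end{equation}
The second bound follows from the relative isoperimetric inequality.

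\emph{Step 2: the fields.} Outside $Z$ there is a chart with $|\nabla\theta-I|\le C\alpha$, unique modulo $\Lambda$. Thus $u(x):=x-\theta(x)$ is a map into $\R^3/\Lambda$. We extend it to $Z$ as in \cite{ABO}: by zero on the remaining vertices, by shortest geodesics on the remaining edges, and $0$-homogeneously on the remaining faces and cubes. Let $\beta:=\nabla u$. Its $L^{3/2}$ norm on each unit cube is bounded, and it vanishes on the cubes that do not touch the complement of $Z$. Moreover $T_X:=\curl\beta$ is a cycle with bounded multiplicities on the dual edges near $\partial Z$.

Let $\cG$ be the set of points at distance more than a large constant from $Z$. Let $\fm$ be the sum of $\sv\,dx$, $|T_X|$, $\cH^2\res\partial Z$, and the Lebesgue measure on a fixed neighbourhood of $\partial Z$ containing the complement of $Z\cup\cG$ in its interior. By \eqref{eq:Z}, $\fm(k\Om_2)\le kP$.

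For an atom $x_p$ near $\cG$ we can write $x_{p+a}-x_p=R_p(a+w'_a)$ for $a\in\cN$, where $R_p$ is the rotation minimising $|w'|$. Then $|R_p-I|\le C\alpha$ and $|w'|\le C\sqrt\sv\le C\alpha$. Let $\mathsf Pw$ be the symmetric matrix $A$ minimising $\mathfrak q(w-A\cN)$. The map $\mathsf P$ is linear and $\mathsf P(A\cN)=\sym A$. Define
\[
e_p:=R_p(\mathsf Pw')R_p^T,\qquad e:=\sum_p\chi(\theta-p)\,e_p\ \text{ on }\cG,\qquad e:=0\ \text{ elsewhere}.
\]
By Taylor's formula and the $\mathfrak q$-orthogonality of the projection,
\[
V(\cC_{x_p})\ge\mathfrak q(w'-fm\cN)-C\alpha\sv\ge\cQ(e_p-fmI)-C\alpha\sv .
\]
We sum, using Jensen's inequality and $\int\chi(\theta-p)=1+O(\alpha)$. The errors are $C\alpha\int\sv=o(k)$, a term $Cfk(\int\sv)^{1/2}$ due to \eqref{eq:m}, and $Cf^2|k\Om_2\setminus\cG|$. This proves (a).

\emph{Step 3: proof of (b).} Here $s$ denotes the size in atomic units. If $Z$ fills at least half of $D$, then $|D\setminus Z|\le C(Ms)^{3/2}$ by the isoperimetric inequality. So $\int_{D'}(|e|+|\beta|)\le C(Ms)^{3/2}$, and we take $R=I$.

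Otherwise $|D\setminus\cG|\le C(Ms)^{3/2}$. We apply \eqref{eq:CG} to $A:=I-\beta$ and find a rotation $R$ with $\|A-R^T\|_{L^{3/2}(D)}\le CMs$. In particular $|R-I|\le C\alpha$. The function $\mathsf h:=|A-R^T|+\sqrt\sv$ is bounded on $\cG$, so
\[
\int_{\cG\cap D}\mathsf h^2\le C(Ms)^{3/2},\qquad\int_{\cG\cap D}\mathsf h\le CMs^2 .
\]
Let $w_a(p):=R^T(x_{p+a}-x_p)-a$ and $H:=R^T\nabla Y-I$. Both are $O(\mathsf h)$. Since $\mathsf P$ vanishes on infinitesimal rotations, $e_p=R(\mathsf Pw(p))R^T+O(\mathsf h^2)$. Furthermore
\[
\sum_p\chi(z-p)w_a(p)=\int_0^1H(z+\lambda a)a\,d\lambda,\qquad
RHR^T=(RA)^{-1}-I=I-RA+O(\mathsf h^2).
\]
We multiply by $\tau$, integrate, and undo the shifts by $\lambda a$. Since $\det\nabla Y=1+O(\mathsf h)$, we obtain
\[
\Big|\int\tau:e-\int\tau:(I-RA)\Big|\le C\|\tau\|_\infty(Ms)^{3/2}+C\|\nabla\tau\|_\infty Ms^2,
\]
where the first term also accounts for the region near and outside $\partial\cG$. As $\int\tau=0$, we have $\int\tau:(I-RA)=\int\tau:R\beta$. Rescaling gives (b).

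\emph{Step 4: proof of (c).} If $X$ and $X'$ differ by one atom, their fields agree outside $Z\cup Z'$ and a bounded ball. By \eqref{eq:Z} the rescaled fields are $k^{-1/2}L^C$-close in $L^1$.

If $X$ is coherent, there is a global chart $\theta^*$ on $k\Om_1$. By \cite{FJM}, $\int|\nabla\theta^*-R|^2\le CkL^3$ for some $R\in O(3)$. Since $\nabla\theta^*\in G(I-\beta)$ outside $Z$, we may assume that $R$ is close to $I$. Then $I-\beta=\nabla\theta^*$ outside $Z$ and a set of volume $CkL^3$, and we conclude in the same way.
\end{proof}

\subsection{Estimates on the cost of dislocation networks}

A network of diameter $a$ and mass $M$ has $\|\mu\|_{*,\Om}\le CaM$ and $|W(\mu)|\le Ca^{1/2}M$. Approximating $\Phi$ uniformly, we also have for every $\eps>0$
\begin{equation}\label{eq:Wcont}
|W(\mu)-W(\mu')|\le\eps\big(\Psi(\mu)+\Psi(\mu')\big)+C_\eps\|\mu-\mu'\|_{*,\Om}.
\end{equation}

\begin{lemma}\label{lem:sweep}
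Let $\delta\le1$.
\begin{enumerate}
\item[(a)] If $\frac12\Psi-\kappa W\le B$ along a $\delta$-sweep, then $\Psi\le C(B,w,\kappa)$ up to and including the first index at which $W\ge w$. Up to that index, the increments of $W$ tend to zero uniformly as $\delta\to0$.
\item[(b)] If a $\delta$-sweep has $\max\cI_\kappa\le B$ and ends at a network with $\cI_\kappa<0$, then for every $w$ there is a $2\delta$-sweep with $\max\cI_\kappa\le B+\delta$ that reaches $\{W\ge w\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:Wcont}. For (b), note that $W>0$ at the endpoint. Add to the endpoint a slightly translated copy of the sweep, and iterate. For generic translations no segments overlap, so $\Psi$ is additive. Moreover $\Psi$ is upper semicontinuous under translations, since $\overline\Om$ is closed.
\end{proof}

Suppose that $m$ is Lipschitz, so that $\sigma^0$ is continuous on $\overline\Om$. For $x\in\Om$ let $H_x:=\R^3$, and for $x\in\partial\Om$ let $H_x$ be the closed tangent half-space containing $\Om$. For a surface $S$ with coefficient $b$ and normal $n$, put $W_x(S):=\int_{S\cap H_x}b\cdot\sigma^0(x)n\,d\cH^2$. We define the isoperimetric constant
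\[
\Gamma:=\inf\big\{\Psi(\partial S;H_x)\,|W_x(S)|^{-1/2}\colon x\in\overline\Om,\ W_x(S)\ne0\big\}.
\]

\begin{proposition}\label{prop:B}
We have $0<\kappa_c<\infty$, and $\cB(\kappa)/\kappa$ is nonincreasing. Moreover $\cB(\kappa)=\infty$ for $\kappa<\kappa_c$, and $0<\cB(\kappa)<\infty$ for $\kappa>\kappa_c$. If $m$ is Lipschitz, then $\kappa\,\cB(\kappa)\to\Gamma^2/4\in(0,\infty)$ as $\kappa\to\infty$.
\end{proposition}

\begin{proof}
We have $|W|\le C\Psi$, and $W\not\equiv0$ because $\curl\Phi\ne0$. The monotonicity follows from $\cI_\kappa/\kappa=\Psi/\kappa-W$. For $\kappa<\kappa_c$ we use $\cI_\kappa\ge(\kappa_c-\kappa)W$. For $\kappa>\kappa_c$ we grow a network with $\cI_\kappa<0$ from a point by homotheties, and apply Lemma~\ref{lem:sweep}(b).

Each connected component of the support of $\mu$ in $\overline\Om$ has diameter at most $C\Psi(\mu)$. It is either closed or meets $\partial\Om$, where $\Phi=0$. Hence $|W|\le C\Psi^{3/2}$. By Lemma~\ref{lem:sweep}(a), fine sweeps pass arbitrarily close to every positive value of $W$. So $\cB(\kappa)\ge\sup_w(cw^{2/3}-\kappa w)>0$.

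Now let $m$ be Lipschitz, and consider a component with small line tension $\Psi$. If it meets $\partial\Om$, flatten the boundary near a contact point $x$ by a diffeomorphism with gradient $I+o(1)$, and approximate the image by polygons. Otherwise let $x$ be any of its points. The cone from $x$ has mass at most $C\Psi^2$. Stokes' theorem and the continuity of $\sigma^0$ give $|W|\le(\Gamma^{-2}+o(1))\Psi^2$. Cones also show that $\Gamma>0$. Summing over the components, the inequality holds for all networks with small $\Psi$. Looking at the level $W=\Gamma^2/(4\kappa^2)$, we get $\liminf\kappa\cB(\kappa)\ge\Gamma^2/4$.

Conversely, take a nearly optimal pair $(x,S)$ and dilate $\partial S$ about $x$ by a small factor $\lambda$. With the appropriate orientation,
\[
\cI_\kappa\le\lambda\Psi(\partial S;H_x)-\kappa\lambda^2\big(|W_x(S)|-o(1)\big).
\]
The right-hand side becomes negative for $\lambda$ of order $1/\kappa$. Maximising it in $\lambda$ and using Lemma~\ref{lem:sweep}(b) gives the reverse inequality.
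\end{proof}

\section{The limiting variational problem}\label{sec:lim}

We first recall four standard tools. For a square $F$, let $T(F)\in\Lambda$ be the flux of a cycle $T$ through $F$, that is, the Burgers vector of the circuit $\partial F$. On squares of side $r$ we use the measure $dF$ given by $r^{-2}$ times the Lebesgue measure of the centre, times the uniform probability on orientations. The bounds in (T1) and (T2) are local: the right-hand side is evaluated on a $Cr$-neighbourhood of the set considered.

\begin{enumerate}
\item[(T1)] \emph{Fluxes.} The function $y\mapsto T(F+y)$ has $L^1$ norm at most $r^2|T|$ and, since $\dv T=0$, total variation at most $Cr|T|$. Hence weak convergence of divergence-free measures with bounded mass implies convergence of fluxes in $L^1_{\rm loc}(dF)$. Also $\int|\partial S(F)|\,dF\le C|S|/r$.

\item[(T2)] \emph{Grids} \cite{FF}. Given a cubic grid of side $r$ in random position and orientation, let $\cP_rT$ be the chain with coefficient $T(F)$ on the edge dual to each face $F$. If $T$ is a cycle, so is $\cP_rT$, and $T-\cP_rT=\partial S$ for a surface $S$ obtained by coning from the centres of the cubes. In expectation, $|\cP_rT|\le C\int|T(F)|\,dF$ and $|S|\le Cr|T|$.

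\item[(T3)] \emph{Growth} \cite{Jer,San}. Start from finitely many axis-parallel cubes of total side $a$. Let all sides grow like $e^\lambda$, merging cubes when they meet. At time $\lambda$ the cubes $D$ are disjoint and have total side at most $e^\lambda a$. By the coarea formula, the time integral of $\sum_D\mathrm{side}(D)\,|T\cap\partial D|$ is at most twice the mass of $T$ in the region swept out. Here $|T\cap\partial D|$ is the mass of the slice. The same holds for surfaces and for weighted masses.

\item[(T4)] \emph{Splitting.} Let $\psi^*(b,t):=\min\{\sum\psi(b_i,t)\colon b_i\in\Lambda,\ \sum b_i=b\}$. It is subadditive and comparable to $|b|$ on $\Lambda$. Replace each segment of a chain by slightly bent copies with the same endpoints. This changes the chain arbitrarily little in $\|\cdot\|_*$, avoids any given overlaps, and makes its $\psi$-cost arbitrarily close to the original $\psi^*$-cost.
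\end{enumerate}

\subsection{Compactness and lower bound}\label{sec:low}

Let $T$ be a cycle, $s>0$, $N\in\mathbb N$, and $r:=s/N$. For a set $U$, let $\nu(U)$ be the integral of $|T(F)|$ over the squares of side $r$ with centre in $U$. We subdivide each square $F'$ of side $8s$ into squares $F$ of side $r$. For a cube $Q$ of side $s$ we put
\[
\sD(Q):=\int\Big(\sum_{F\subset F'\cap Q}|T(F)|-\max_{F\subset F'\cap Q}|T(F)|\Big)\,dF'+\frac{|T|(2Q)}N .
\]
This is small when most planes meet $T$ in $Q$ essentially at one point. Let $Q_\eta$ be the concentric open cube of side $(1-\eta)s$.

\begin{lemma}\label{lem:line}
For all small $\eta,\eps_1>0$ there is $\eps_0>0$ with the following property. If $\sD(Q)\le\eps_0\nu(Q)$, there is a straight dislocation $T_Q=b\otimes t\,\cH^1\res\ell$, with $b\in\Lambda$, such that
\begin{gather}
\eta s|b|+|T_Q|(Q_\eta)\le C\nu(Q),\qquad\nu(Q_{4\eta})\le C|T_Q|(Q_{2\eta})+\eps_1\nu(Q),\label{eq:S1}\\
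s^{-1}\|T-T_Q\|_{*,Q_\eta}+\int_{F\subset Q_\eta}|T(F)-T_Q(F)|\,dF\le\eps_1\nu(Q).\label{eq:S2}
\end{gather}
In the last integral the squares have side $\eta^2s$. The constant $C$ is independent of $\eta$ and $\eps_1$.
\end{lemma}

\begin{proof}
We may take $s=1$ and $\nu(Q)>0$. Since $\nu(Q)\le C|T|(2Q)$, we have $N\ge c/\eps_0$.

Consider the squares $F'$ whose centre is within distance $1$ of the projection of the centre of $Q$ on their plane $\Pi$. They contain $\Pi\cap Q$, and $dF'$ induces a multiple of the invariant measure $d\Pi$ on planes. For $\phi\in C_c^\infty(Q_{\eta/2})$ the slice $T_\Pi$ satisfies
\[
T_\Pi(\phi)=\sum_F\phi(x_F)T(F)+O\big(\|\nabla\phi\|_\infty|T_\Pi|(Q)/N\big),
\]
where $x_F$ is the centre of $F$. If $\phi$ and $\phi'$ have disjoint supports, the square with the largest flux contributes to at most one of the two sums. Hence
\begin{equation}\label{eq:two}
\int\min\{|T_\Pi(\phi)|,|T_\Pi(\phi')|\}\,d\Pi\le C_{\phi,\phi'}\sD(Q).
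\end{equation}
Let $\phi_0$ be a cut-off function equal to $1$ on $Q_{3\eta}$ and supported in $Q_{2\eta}$. If the square with the largest flux lies in $Q_{3\eta}$, the same expansion bounds that flux by $|T_\Pi(\phi_0)|$ plus the other fluxes and the error term. Hence
\begin{equation}\label{eq:nocanc}
\nu(Q_{4\eta})\le C\int|T_\Pi(\phi_0)|\,d\Pi+C_\eta\sD(Q).
\end{equation}

Suppose that the lemma fails along a sequence with $\eps_0\to0$, and divide each cycle by $\nu(Q)$. We obtain measures $T_j$ with $\sD(Q)\to0$. By (T2), $T_j=\widetilde T_j+\partial S_j$ in $Q_{\eta/2}$, where $\widetilde T_j$ has mass at most $C$ and $S_j$ has vanishing mass. Up to a subsequence, $\widetilde T_j$ converges weakly to a divergence-free measure $T_\infty=\mathsf A|T_\infty|$.

The fluxes of $T_j$ converge by (T1). The functions $T_{j,\Pi}(\phi)$ converge in $L^1(d\Pi)$ too. Indeed, the slice of a divergence-free measure, tested with $\phi$, is the integral of that measure against $\nabla\phi$ over a half-space, while the contribution of $\partial S_j$ tends to zero in $L^1$. This formula also shows that $T_{\infty,\Pi}(\phi)$ is bounded.

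By \eqref{eq:two}, $T_{\infty,\Pi}(\phi)\otimes T_{\infty,\Pi}(\phi')=0$ for a.e.\ $\Pi=\{x\cdot n=z\}$. As a function of $z$, $T_{\infty,\Pi}(\phi)$ is the density of the image of $\phi\,\mathsf An\,|T_\infty|$ under $x\mapsto x\cdot n$. We integrate the product in $z$, by mollifying one factor, and then in $n$ against a continuous weight $w$. This gives a two-point formula of the kind used in \cite{Pohl}:
\[
\iint\frac{\phi(x)\phi'(y)}{|x-y|}\int_{n\perp x-y}w(n)\,\mathsf A_xn\otimes\mathsf A_yn\;d\cH^1(n)\,d|T_\infty|(x)\,d|T_\infty|(y)=0 .
\]
The measure $|T_\infty|$ has no atoms, and $\phi,\phi',w$ are arbitrary. So for a.e.\ pair $(x,y)$, one of $\mathsf A_x,\mathsf A_y$ vanishes on the plane $(x-y)^\perp$.

When $\mathsf A_x=b\otimes t$ has rank one, let $\ell_x:=x+\R t$; otherwise let $\ell_x:=\emptyset$. We have shown that $y\in\ell_x$ or $x\in\ell_y$ for a.e.\ pair. By Fubini's theorem, the points $x$ with $|T_\infty|(\ell_x)=0$ form a null set. Thus $T_\infty$ is carried by countably many lines and is tangent to them. Two distinct lines would violate the alternative. So there is at most one line, and its coefficient $b_\infty$ is constant because $\dv T_\infty=0$.

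If the line misses $Q_\eta$, we take $b=0$. Otherwise it has length at least $\eta/2$ in $Q_{\eta/2}$, so $|b_\infty|\le C/\eta$. Choose a small square crossed by the line on which the fluxes converge, along a further subsequence, and let $b\in\Lambda$ be the flux of the original cycle through it. Then $b/\nu(Q)\to b_\infty$. The above convergences and \eqref{eq:nocanc} yield \eqref{eq:S1} and \eqref{eq:S2} for large $j$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:low}
Let $\eps>0$ and let $k$ be large. To every admissible $X$ with $E_k(X)\le kL^3$ one can assign a network $\mu_X$ such that
\begin{equation}\label{eq:low}
\frac{E_k(X)-\cE_0f^2k^3}{kL}\ge(1-\eps)\Psi(\mu_X)-\kappa W(\mu_X)-\eps .
\end{equation}
Moreover $\|\mu_X-\mu_{X'}\|_{*,\Om}\le1/L$ if $X$ and $X'$ differ by one atom, and $\|\mu_X\|_{*,\Om}\le1/L$ if $X$ is coherent.
\end{theorem}

\begin{proof}
Let $T=T_X$, $\beta$, $e$, $\fm$ be given by Proposition~\ref{prop:field}. We fix a small dyadic number $\eta$, then a large dyadic number $K$, then a small $\eps_1<\eta$, and finally let $k\to\infty$. The constants $C$ do not depend on these choices, and $C_\eta$ depends only on $\eta$. All estimates are uniform in $X$. We consider the scales
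\[
s\in\{K^{-j}\colon j\in\mathbb N\}\cap[k^{-1+\eta},k^{-\eta}],\qquad r:=s/N,
\]
where $N$ is a dyadic number in $[P^3,2P^3]$. There are $(1-2\eta)L/\log K+O(1)$ such scales.

\emph{Step 1: typical scales.} Let $i_0$ be an integer larger than $4C_0+1$. For $-1\le i\le i_0$ set $M_i:=N^{8(i+1)}$ and $U_i:=\Om_{4-i/i_0}$. For $i\ge0$ define
\[
h_i(a):=\begin{cases}a\,(1+\log(M_i/a))&\text{if }a\le M_i,\\M_i&\text{if }a\ge M_i,\end{cases}
\qquad
H_i(\rho):=\int_{F\subset U_i}h_i(|T(F)|)\,dF,
\]
where the squares have side $\rho$. The function $h_i$ is concave and nondecreasing, and $2h_i(a)-h_i(2a)\ge c\min\{a,M_i\}$. Adding numbers $a_1\ge a_2\ge\dots\ge0$ one at a time, we get
\[
\sum_jh_i(a_j)-h_i\Big(\sum_ja_j\Big)\ge c\sum_{j\ge2}\min\{a_j,M_i\}.
\]
Fluxes are additive, so $H_i$ is nonincreasing along dyadic scales and
\begin{equation}\label{eq:defect}
H_i(r)-H_i(8s)\ge c\int_{F'\subset U_i}\ \sum_{F\subset F',\,F\ne F^*}\min\{|T(F)|,M_i\}\,dF',
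\end{equation}
where $F^*$ is the subsquare with the largest flux.

Since $0\le H_i\le CP\log L$, the function $\log(H_i+1/P)$ varies by at most $C\log L$. Each interval $[r,8s]$ contains $C\log L$ dyadic scales. Hence the increments of $\log(H_i+1/P)$ over these intervals sum to at most $C(\log L)^2$. It follows that all but $o(L)$ scales are \emph{typical}, in the sense that
\begin{equation}\label{eq:typ}
H_i(r)-H_i(8s)\le L^{-3/4}\big(H_i(r)+1/P\big)\qquad\text{for }0\le i\le i_0 .
\end{equation}

\emph{Step 2: good cubes.} Fix a typical scale $s$. We first set aside the regions where the defects are very dense. Consider the points $x\in U_i$ with $\fm(B_{100s}(x))\le N^{-3}M_is$, and the inner parallel sets of this set at the distances $100js$, $j\le L$. On these nested sets $\nu+1/P$ lies between $1/P$ and $CP$. So two consecutive ones, $O_i'\subset O_i$, satisfy
\[
\nu(O_i)\le2\Theta_i,\qquad\text{where }\Theta_i:=\nu(O_i')+1/P .
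\]
By Vitali's lemma,
\begin{equation}\label{eq:cover}
U_{i-1}\setminus O_i'\ \text{ is covered by at most }CPN^3/(M_is)\text{ balls of radius }CLs .
\end{equation}
Using $h_i(|b|)\le C|b|\log L$ for $b\in\Lambda$ on $O'_{i+1}$, and $h_i\le M_i$ elsewhere, we obtain
\[
H_i(r)\le C\nu(O_{i+1}')\log L+CPN^5L^3M_i/M_{i+1}\le C\Theta_{i+1}\log L .
\]
As $1/P\le\Theta_i\le CP$, some $i<i_0$ has $\Theta_{i+1}\le L^{1/2}\Theta_i$. We fix this $i$ and write $O,O',M,\Theta_s$ for $O_i,O_i',M_i,\Theta_i$. By \eqref{eq:typ}, the right-hand side of \eqref{eq:defect} is $o(\Theta_s)$.

By averaging over translations, choose a grid of cubes $Q$ of side $s$ such that
\begin{equation}\label{eq:shell}
\nu\Big(O\setminus\bigcup Q_{4\eta}\Big)\le C\eta\,\Theta_s .
\end{equation}
A cube meeting $O'$ lies well inside $O$ and has $\fm(2Q)\le N^{-3}Ms$. By (T1) and the Sobolev inequality, the $L^{3/2}$ norm of $y\mapsto T(F+y)$, over the translates contained in $Q$, is at most $Cr|T|(2Q)$. Therefore
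\[
\int_{F\subset Q}\big(|T(F)|-M\big)_+\,dF\le Cr^{-2}M^{-1/2}\big(r|T|(2Q)\big)^{3/2}\le C\frac{|T|(2Q)}N .
\]
This removes the truncation in \eqref{eq:defect}. Summing over the cubes that meet $O'$ gives
\[
\sum\sD(Q)\le o(\Theta_s)+CP/N=o(\Theta_s).
\]

Call such a cube \emph{good} if Lemma~\ref{lem:line} applies to it, and \emph{bad} otherwise. The bad cubes have total $\nu$-measure $o(\Theta_s)$. For a good cube write $T_Q=b_Q\otimes t_Q\,\cH^1\res\ell_Q$, and set
\[
\Sigma_s:=\sum_{Q\text{ good}}\psi^*(b_Q,t_Q)\,\cH^1(\ell_Q\cap Q_{2\eta}).
\]
By \eqref{eq:S1} and \eqref{eq:shell}, $\nu(O')\le C\Sigma_s+C\eta\Theta_s$. For small $\eta$ this gives
\begin{equation}\label{eq:Theta}
\Theta_s\le C\Sigma_s+C/P,\qquad\Sigma_s\le C\Theta_s .
\end{equation}

\emph{Step 3: a cycle at scale $s$.} Let $\cP$ be the projection (T2) on a random grid of side $\eta^2s$, and let $\gamma_Q:=T_Q\res Q_{2\eta}$. Let $c_Q$ consist of the two short segments that close up $\gamma_Q-\cP\gamma_Q$. By \eqref{eq:S1}, its mass is at most $C\eta\nu(Q)$. Define the cycle
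\[
\mu':=\cP T+\sum_{Q\text{ good}}(\gamma_Q-\cP\gamma_Q+c_Q).
\]
Consider a dual edge that meets $O'$, with face $F$. Its coefficient in $\cP T-\sum\cP\gamma_Q$ is of one of two kinds. Either it equals $T(F)-T_Q(F)$, with $F\subset Q_\eta$ and $Q$ good. Or it equals $T(F)$, with $F$ contained in a bad cube or in the set appearing in \eqref{eq:shell}.

We estimate the first kind by \eqref{eq:S2}, and the second by subdividing $F$ into squares of side $r$. For a suitable grid, $\mu'-\sum\gamma_Q$ then has mass at most $C\eta\Theta_s$ in $O'$. In addition $|\mu'|(\Om_5)\le CP$ and $\|\mu'-T\|_{*,\Om_5}\le C_\eta sP$.

It remains to treat $\Om_5\setminus O'$. By \eqref{eq:cover} it is covered by cubes of total side at most $CPL/N^5$. We grow them as in (T3) up to time $1/\eta$. At some time, the cones over the slices of $\mu'$, in the cubes contained in $\Om_5$, have total mass at most $C\eta|\mu'|(O')\le C\eta\Theta_s$. We replace $\mu'$ by these cones inside those cubes, and apply (T4). Since the cubes are much smaller than $\omega$ and $P^{-2}$, we obtain a cycle $\mu_s$ in $\Om_6$ with
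\begin{equation}\label{eq:mus}
\Psi(\mu_s;\Om_6)\le(1+C\eta)\Sigma_s+C/P,\qquad\|\mu_s-T\|_{*,\Om_6}\le1/P .
\end{equation}

\emph{Step 4: a test stress at scale $s$.} Let $Q$ be good with $b=b_Q\ne0$, and rescale so that $s=1$. Put $\lambda:=\min\{1,B_0/|b|\}$, where the constant $B_0$ is so large that $\lambda\psi(b,t)\ge\psi^*(b,t)$. Let $\beta_Q$ be the field of $T_Q$, and let $\sigma$ be the mollification of $\lambda\C\beta_Q$ at scale $1/K$. Let $\zeta\in C_c^\infty(Q_{3\eta/2};[0,1])$ be equal to $1$ on $Q_{2\eta}$.

The vector field $\dv(\zeta\sigma)=\sigma\nabla\zeta$ is orthogonal to rigid motions. It is therefore the divergence of a symmetric field $\sigma'$ supported in $\overline{Q_{3\eta/2}}$, with a gain of one derivative. (Apply \cite{CM} once, and once more to remove the skew part.) Since $\sigma$ is bounded in $L^{3/2}$, we have $\|\sigma'\|_{L^3}\le C_\eta$.

The field $\tau_Q:=\zeta\sigma-\sigma'$ is symmetric and divergence free, with $\|\tau_Q\|_{L^1}\le C_\eta$ and $\|\tau_Q\|_\infty\le C_\eta K$. Moreover $\tau_Q=\curl\Phi_Q$, where $\Phi_Q\in C_c^\infty(Q_\eta)$ has $C^2$ norm bounded in terms of $\eta$ and $K$. Integration in polar coordinates around $\ell_Q$ gives
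\begin{align*}
\int\tau_Q:\beta_Q-\int\cQ^*(\tau_Q)&\ge\psi(b,t)\log K\int_{\ell_Q}(2\lambda\zeta-\lambda^2\zeta^2)\,d\cH^1-C_\eta|b|\\
&\ge\psi^*(b,t)\,\cH^1(\ell_Q\cap Q_{2\eta})\log K-C_\eta\nu(Q).
\end{align*}

Let $R$ be given by Proposition~\ref{prop:field}(b) for this cube. Then
\[
\int\tau_Q:R\beta=\int R^T\Phi_Q:dT,\qquad\int\tau_Q:\beta_Q=\int\Phi_Q:dT_Q .
\]
By \eqref{eq:S2} and $|R-I|\le C\alpha$, these differ by at most $\nu(Q)$, once $\eps_1$ is small and $k$ is large. The error in Proposition~\ref{prop:field}(b) tends to zero, while $\nu(Q)\ge c\eta$ by \eqref{eq:S1}. So the above inequality also holds with $e$ in place of $\beta_Q$.

Scaling back and summing over the cubes, we obtain a field $\tau_s$ with
\begin{equation}\label{eq:taus}
\int\tau_s:e-\int\cQ^*(\tau_s)\ge\Sigma_s\log K-C_\eta\Theta_s,\qquad
\|\tau_s\|_\infty\le\frac{C_\eta K}s,\qquad\|\tau_s\|_{L^1}\le C_\eta s\,\Theta_s .
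\end{equation}

\emph{Step 5: conclusion.} Let $\Phi^0$ be the mollification of $\Phi(\cdot/(1-8\omega))$ at scale $c\omega$, so that it is supported in $\Om_7$. The field $\tau^0:=-\curl\Phi^0$ is symmetric, and
\[
\|\tau^0-\sigma^0\|_{L^2}\le C\omega^{1/4}=CL^{-2},\qquad\|\Phi^0-\Phi\|_\infty\le C\omega^{1/2},\qquad\|\nabla^j\Phi^0\|_\infty\le C\omega^{-j}.
\]
We insert $\tau:=kf\tau^0+\sum_s\tau_s$, with the sum over typical scales, into the inequality
\[
\cQ(e-kfmI)\ge\tau:(e-kfmI)-\cQ^*(\tau).
\]
By \eqref{eq:taus}, the mixed term between $\tau_s$ and $\tau_{s'}$ with $s'=sK^{-j}$ is at most $C_\eta K^{1-j}\Theta_{s'}$. The terms that pair $\tau_s$ with $kf\tau^0$ or $kfmI$ sum to $o(1)$, because $s\le k^{-\eta}$. Note also that $-\int\sigma^0:mI-\int\cQ^*(\sigma^0)=\cE_0$. Proposition~\ref{prop:field}(a),(b) now gives, for a rotation $R$ with $|R-I|\le C\alpha$,
\[
\frac{E_k(X)}k\ge(kf)^2\cE_0-kf\int R^T\Phi^0:dT+\sum_s\big(\Sigma_s\log K-C_\eta\Theta_s\big)-C .
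\]
By \eqref{eq:Theta}, if $K$ is large in terms of $\eta$, the sum is at least $(1-C\eta)L\min_s\Sigma_s-o(1)$.

Take a scale attaining this minimum. Dilate $\mu_s$ so that $\Om_7$ becomes $\Om$, and close it up outside $\overline\Om$. This defines $\mu_X$. By \eqref{eq:mus},
\[
\Psi(\mu_X)\le(1+C\eta)\Sigma_s+o(1),\qquad
\int R^T\Phi^0:dT=W(\mu_X)+o(1)\big(1+\Psi(\mu_X)\big).
\]
This proves \eqref{eq:low} for small $\eta$. The last two assertions follow from \eqref{eq:mus} and Proposition~\ref{prop:field}(c), since the dilation does not depend on $X$.
\end{proof}

\subsection{Upper bound}\label{sec:up}

Let $\mu$ and $\gamma$ be networks, with $\gamma$ supported in a closed cube $D$. Let $\gamma_\lambda$ be the image of $\gamma$ under the homothety of ratio $\lambda$ about the centre of $D$. A \emph{move} is the family $\mu+\gamma_\lambda$, $0\le\lambda\le1$, traversed in either direction. Its \emph{height} is
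\begin{equation}\label{eq:height}
\Psi(\mu)+\Psi(\gamma;\R^3)+2\sqrt{\Psi(\mu;D\cap\overline\Om)\,\Psi(\gamma;\R^3)}-\kappa\min_\lambda W(\mu+\gamma_\lambda).
\end{equation}

\begin{proposition}\label{prop:up}
Suppose that finitely many moves of height at most $B$, with $B\ge0$, lead from $0$ to a network $\bar\mu$. Then there are paths $X_0,\dots,X_n$, with $X_0$ coherent, such that
\[
\max_jE_k(X_j)\le\cE_0f^2k^3+(B+o(1))kL,\qquad
E_k(X_n)\le\cE_0f^2k^3+(\cI_\kappa(\bar\mu)+o(1))kL .
\]
In particular $E_k^{\coh}\le\cE_0f^2k^3+o(kL)$.
\end{proposition}

\begin{proof}
Concatenate the moves into a family $\mu(\lambda)$. Let $d$ be the distance to the union of the moving segments and of all the fixed segments and centres occurring in the moves. The kernel representation gives $|\nabla^j\beta_{\mu(\lambda)}|\le Cd^{-1-j}$ uniformly in $\lambda$.

At a distance $a$ from the vertices, the field of a fixed network $\mu$ near one of its segments differs from the straight field by $O(1/a)$. Hence, for bounded open sets $U$,
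\[
\int_{U\cap\{d>1/k\}}\cQ(\beta_\mu)\le\big(\Psi(\mu;\overline U)+o(1)\big)L .
\]
By scaling, the integral of $\cQ(\beta_{\gamma_\lambda})$ over $\{d>1/k\}$ is at most $(\Psi(\gamma;\R^3)+o(1))L$, uniformly in $\lambda$. Moreover $\beta_{\gamma_\lambda}$ is uniformly bounded outside any neighbourhood of $D$. We apply the triangle inequality in a small neighbourhood of $D$. It follows that the integral of $\cQ(\beta_{\mu(\lambda)})$ over the part of $\{d>1/k\}$ within $C/k$ of $\Om$ is at most $L$ times the sum of the first three terms of \eqref{eq:height}, up to $o(L)$.

Let $u_\lambda$ be the Volterra displacement of $\mu(\lambda)$. It is defined modulo $\Lambda$, has gradient $\beta_{\mu(\lambda)}$, and is continuous in $(\lambda,x)$ away from the lines. Let $u_k^0$ be the mollification at scale $\omega$ of an extension of $u^0$. Then $\nabla u_k^0\to\nabla u^0$ in $L^3(\Om)$, the $L^2$ distance is at most $CL^{-2}$, and the derivatives of $u_k^0$ are bounded by powers of $L$. We set
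\[
\theta_\lambda(x):=x-kf\,u_k^0(x/k)-u_\lambda(x/k)\in\R^3/\Lambda .
\]
Let $X(\lambda)$ be the set of zeros of $\theta_\lambda$ that lie within $3\varrho$ of $k\Om$ and have $kd(x/k)>\varrho_0$, where $\varrho_0$ is a large constant.

On this region $\nabla\theta_\lambda$ is close to $I$. So the atoms are separated as in (V4), and $X(\lambda)$ is admissible. The $O(k)$ atoms with $kd\le2\varrho_0$ contribute $O(k)$ to the energy. The other atoms in $k\Om$ have complete clusters, and Taylor's formula gives
\[
V(\cC_x)=\cQ\big(f(\nabla u_k^0-mI)+k^{-1}\beta_{\mu(\lambda)}\big)(x/k)+O\big((kd)^{-3}+L^Ck^{-3}\big).
\]
The errors sum to $O(k)$. By \eqref{eq:m}, so does the error made in replacing the sum by an integral.

We expand the square. The first term gives $\cE_0f^2k^3+o(k)$. The mixed term gives $-(\kappa W(\mu(\lambda))+o(1))kL$, since $\beta_{\mu(\lambda)}$ is bounded in $L^{3/2}$. The last term was estimated above. This proves the required bounds for $X(\lambda)$. The same construction with no lines and no cores gives a coherent $X_0$.

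To obtain a path, first remove from $X_0$ the $O(k)$ atoms of the cores, one at a time. Then take steps in $\lambda$ so small that the zeros of $\theta_\lambda$ move by at most $k^{-10}$. In each step replace the atoms one by one, and add or remove those that cross the boundary of the region. An intermediate configuration differs from some $X(\lambda)$ by displacements of size $k^{-10}$, by one vacancy, and by atoms at that boundary. It therefore satisfies the same bound.
\end{proof}

The next lemma turns a sweep into moves.

\begin{lemma}\label{lem:interp}
Let $\Om^+$ be a bounded open set containing $\overline\Om$, and let $M,\eps>0$. There is $\delta>0$ with the following property. Let $\mu,\mu'$ be networks with $\Psi(\mu;\Om^+),\Psi(\mu';\Om^+)\le M$ and $\|\mu'-\mu\|_{*,\Om^+}\le\delta$. Then finitely many moves of height at most
\[
\max\{\Psi(\mu;\Om^+),\Psi(\mu';\Om^+)\}-\kappa W(\mu)+\eps
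\]
lead from $\mu$ to a network that agrees with $\mu'$ near $\overline\Om$.
\end{lemma}

\begin{proof}
We choose in turn small numbers $\eta$, $\rho$, $r$, and $\delta$. Constants may depend on $M$. Fix an open set $\Om'$ containing $\overline\Om$ and compactly contained in $\Om^+$.

By (T1), the expected mass of $\cP_r(\mu'-\mu)$ near $\overline{\Om'}$ tends to zero with $\delta$. Each nonzero edge has mass at least $cr$, so for a suitable grid there are none. By (T2), $\mu'-\mu=\partial S$ in $\Om'$, with $|S|(\Om')\le Cr$.

Let $\Psi_0:=\Psi(\mu;\cdot)+\Psi(\mu';\cdot)$, restricted to $\Om^+$. The points $x$ with $\Psi_0(B_{2\rho}(x))>\eta$ are covered by $C/\eta$ cubes of side $C\rho$. We grow these as in (T3) up to time $1/\eta$. At a suitable time we obtain disjoint cubes $D_i$, of total side at most $C_\eta\rho$, with two properties for those contained in $\Om'$. First, the cones $c_i,c_i'$ from the centres over the slices of $\mu,\mu'$ on $\partial D_i$ have total line tension at most $C\eta$. Second, the slices of $S$ on the $\partial D_i$ have total mass at most $Cr/\rho$.

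Choose also a grid of side $\rho$ on whose faces the slices of $S$ have total mass at most $Cr/\rho$. The \emph{cells} are the $D_i$ and the nonempty sets $Q\setminus\bigcup D_i$, with $Q$ in the grid. Cells of the second kind have $\Psi_0\le\eta$. We use only the cells whose closure meets $\overline\Om$; for small $\rho$ they lie in $\Om'$. We may assume that all interfaces are transversal to $\mu$, $\mu'$, and $S$.

On each interface we split the slice of $S$ by (T4), bending it inside the interface. For small $r$, the split slices have total line tension at most $\eta$. To each cell $A$ there then corresponds a network
\[
\gamma_A=(\mu'-\mu)\res A+s_A,
\]
where $s_A$ consists of the split slices on $\partial A$. These cancel across common interfaces, so $\mu+\sum\gamma_A$ agrees with $\mu'$ near $\overline\Om$.

We add the $\gamma_A$ one at a time, beginning with the cells where $\Psi(\mu';A)\le\Psi(\mu;A)$. With this order, every partial sum has line tension at most $\max\{\Psi(\mu;\Om^+),\Psi(\mu';\Om^+)\}+\eta$ in the union of the closed cells used.

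For a cell of the second kind, $\Psi(\gamma_A;\R^3)\le C\eta$, and we add $\gamma_A$ by one move. For $A=D_i$ we use three moves. We shrink the network $\mu\res D_i-c_i$ to a point, we add the network $c_i'-c_i+s_A$, and we grow $\mu'\res D_i-c_i'$ from a point. In the first and third moves the fixed part has line tension at most $C\eta$ in $D_i$. In the second move the moving part does.

In all cases the first three terms of \eqref{eq:height} exceed the bound for the partial sums by at most $C\sqrt\eta$. Finally, the networks added have diameter at most $C_\eta\rho$ and total mass at most $C$. So $W$ stays within $C_\eta\rho^{1/2}$ of $W(\mu)$.
\end{proof}

We can now prove the main result. We write $\cB(\kappa^-)$ for the left limit of $\cB$ at $\kappa$. By Proposition~\ref{prop:B} it exists, and it equals $\cB(\kappa)$ for all but countably many $\kappa$.

\begin{theorem}\label{thm:main}
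Assume (V1)--(V4), and let $k\to\infty$ with $kf/\log k\to\kappa\in(0,\infty)$.
\begin{enumerate}
\item[(i)] \emph{Coherent energy.} $E_k^{\coh}=\cE_0f^2k^3+o(k\log k)$.
\item[(ii)] \emph{Critical radius.} With the infimum taken over all admissible configurations,
\[
\frac{E_k^{\coh}-\inf E_k}{k\log k}\longrightarrow
\begin{cases}0&\text{if }\kappa<\kappa_c,\\+\infty&\text{if }\kappa>\kappa_c.\end{cases}
\]
\item[(iii)] \emph{Activation energy.}
\[
\cB(\kappa)\le\liminf_{k\to\infty}\frac{\Delta_k}{k\log k}\le\limsup_{k\to\infty}\frac{\Delta_k}{k\log k}\le\cB(\kappa^-).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) follows from Proposition~\ref{prop:up}, and from Theorem~\ref{thm:low} together with \eqref{eq:Wcont}.

If $\kappa<\kappa_c$, then $(1-\eps)\Psi-\kappa W\ge0$ for small $\eps$, and (ii) follows from \eqref{eq:low}. If $\kappa>\kappa_c$, sums of generic small translates of a network with $\cI_\kappa<0$ have arbitrarily negative $\cI_\kappa$. Each such sum is reached from $0$ by one move, and Proposition~\ref{prop:up} applies.

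\emph{Liminf inequality.} Suppose that $\Delta_k<BkL$ along a subsequence, and fix $w,\delta,\eps>0$. For large $k$ take a path as in \eqref{eq:Delta} with energies below $E_k^{\coh}+BkL$. By Theorem~\ref{thm:low} and (i), the networks $0,\mu_{X_0},\dots,\mu_{X_n}$ form a $\delta$-sweep along which
\[
(1-\eps)\Psi-\kappa W\le B+2\eps .
\]
At its endpoint the left-hand side is at most $-1+2\eps$.

Stop the sweep when $W$ first reaches $w$, if it does. By Lemma~\ref{lem:sweep}(a), $\Psi$ is bounded up to that point, independently of $\eps$. Hence $\cI_\kappa\le B+C\eps$. If $W$ never reaches $w$, then $\cI_\kappa<0$ at the endpoint for small $\eps$, and we apply Lemma~\ref{lem:sweep}(b). Since $\eps$, $\delta$, and $w$ are arbitrary, $\cB(\kappa)\le B$.

\emph{Limsup inequality.} Let $\kappa'<\kappa$ and $\cB(\kappa')<B<\infty$. Choose $w$ with $B-(\kappa-\kappa')w\le-2$. For every $\delta\le1$ there is a $\delta$-sweep with $\cI_{\kappa'}\le B$, stopped when $W$ first reaches $w$. By Lemma~\ref{lem:sweep}(a), $\Psi\le M$ along it, with $M$ independent of $\delta$. Moreover $\cI_\kappa\le\kappa B/\kappa'$ along it, and $\cI_\kappa\le-2$ at its endpoint.

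Dilate the sweep by the factor $1+\eps$, and let $\Om^+:=(1+\eps)\Om$. The line tensions in $\Om^+$ are at most $1+\eps$ times the original ones, and the values of $W$ change by at most $CM\eps^{1/2}$. For small $\delta$, Lemma~\ref{lem:interp} applies to consecutive networks.

The resulting moves can be concatenated. Indeed, at each stage the network reached differs from the intended one by a network supported away from $\overline\Om$, and adding such a network changes no height. By Proposition~\ref{prop:up} and (i),
\[
\limsup_{k\to\infty}\frac{\Delta_k}{kL}\le\frac\kappa{\kappa'}B+C\eps^{1/2}.
\]
We let $\eps\to0$, then $B\to\cB(\kappa')$, and finally $\kappa'\to\kappa$.
\end{proof}

\section{Remarks and generalisations}\label{sec:rem}

Since $\log k\sim|\log f|$, Theorem~\ref{thm:main} gives the formulas of the Introduction. For graded wires, Proposition~\ref{prop:B} shows that the barrier does not vanish as $\kappa$ grows: letting first $f\to0$ and then $\kappa\to\infty$,
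\[
\Delta_k\sim\frac{\Gamma^2}4\,\frac{|\log f|^2}f .
\]
The infimum defining $\Gamma$ compares nucleation in the bulk with nucleation at the surface. We do not claim that the optimal network is a single loop. The constants $\kappa_c$, $\cB$, and $\Gamma$ depend on $V$ only through $\C$ and $\Lambda$. In particular the structure of the cores plays no role at this order, and cracks, voids, or rotated grains cannot lower the barrier.

The same proofs apply if the gain $kL$ in \eqref{eq:Delta} is replaced by any fixed positive multiple of it. Part (ii) of the theorem is a statement about energies at this scale. It does not exclude that ground states below the critical radius contain defects whose effect on the energy is $o(kL)$.

Our paths allow atoms to be added and removed, so dislocations may both glide and climb. The lower bound in (iii) holds a fortiori for any smaller class of paths. The upper bound may use climb, and the barrier for pure glide could be larger.

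The model prescribes the composition as a function of the position and assigns no energy to the outer surface. It therefore does not describe intermixing or changes in the shape of the wire. Multilattices, such as the diamond structure, are not treated here.

\begin{thebibliography}{99}\small
\bibitem{ABO} G. Alberti, S. Baldo, G. Orlandi, Variational convergence for functionals of Ginzburg--Landau type, Indiana Univ. Math. J. 54 (2005).
\bibitem{ALP} R. Alicandro, G. Lazzaroni, M. Palombaro, Interactions beyond nearest neighbours and rigidity of discrete energies: a compactness result and an application to dimension reduction, arXiv:1601.05968.
\bibitem{BF} G. E. Beltz, L. B. Freund, On the nucleation of dislocations at a crystal surface, Phys. Status Solidi B 180 (1993).
\bibitem{CG} S. Conti, A. Garroni, Sharp rigidity estimates for incompatible fields as a consequence of the Bourgain Brezis div-curl result, C. R. Math. 359 (2021).
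\bibitem{CGM} S. Conti, A. Garroni, S. M\"uller, Singular kernels, multiscale decomposition of microstructure, and dislocation models, Arch. Ration. Mech. Anal. 199 (2011).
\bibitem{CGO} S. Conti, A. Garroni, M. Ortiz, The line-tension approximation as the dilute limit of linear-elastic dislocations, Arch. Ration. Mech. Anal. 218 (2015).
\bibitem{CGO2} S. Conti, A. Garroni, M. Ortiz, A discrete crystal model in three dimensions: the line-tension limit for dislocations, arXiv:2407.15400.
\bibitem{CS} V. Corica, E. Spadaro, On the energy of semi-coherent intercrystalline interfaces, arXiv:2611.35951.
\bibitem{CM} M. Costabel, A. McIntosh, On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains, Math. Z. 265 (2010).
\bibitem{Dey} A. Dey, A comparison of the Almgren--Pitts and the Allen--Cahn min-max theory, Geom. Funct. Anal. 32 (2022).
\bibitem{EGCS} E. Ertekin, P. A. Greaney, D. C. Chrzan, T. D. Sands, Equilibrium limits of coherency in strained nanowire heterostructures, J. Appl. Phys. 97 (2005).
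\bibitem{FPP} S. Fanzon, M. Palombaro, M. Ponsiglione, A variational model for dislocations at semi-coherent interfaces, J. Nonlinear Sci. 27 (2017).
\bibitem{FF} H. Federer, W. H. Fleming, Normal and integral currents, Ann. of Math. 72 (1960).
\bibitem{FJM} G. Friesecke, R. D. James, S. M\"uller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, Comm. Pure Appl. Math. 55 (2002).
\bibitem{GMS} A. Garroni, R. Marziani, R. Scala, Derivation of a line-tension model for dislocations from a nonlinear three-dimensional energy: the case of quadratic growth, SIAM J. Math. Anal. 53 (2021).
\bibitem{Gin} J. Ginster, Plasticity as the $\Gamma$-limit of a two-dimensional dislocation energy: the critical regime without the assumption of well-separateness, Arch. Ration. Mech. Anal. 233 (2019).
\bibitem{Glas} F. Glas, Critical dimensions for the plastic relaxation of strained axial heterostructures in free-standing nanowires, Phys. Rev. B 74 (2006).
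\bibitem{HS} M. Hochman, P. Shmerkin, Local entropy averages and projections of fractal measures, Ann. of Math. 175 (2012).
\bibitem{Jer} R. L. Jerrard, Lower bounds for generalized Ginzburg--Landau functionals, SIAM J. Math. Anal. 30 (1999).
\bibitem{LL} G. Lauteri, S. Luckhaus, An energy estimate for dislocation configurations and the emergence of Cosserat-type structures in metal plasticity, arXiv:1608.06155.
\bibitem{LPS} G. Lazzaroni, M. Palombaro, A. Schl\"omerkemper, A discrete to continuum analysis of dislocations in nanowire heterostructures, arXiv:1308.3505.
\bibitem{LPS2} G. Lazzaroni, M. Palombaro, A. Schl\"omerkemper, Rigidity of three-dimensional lattices and dimension reduction in heterogeneous nanowires, arXiv:1501.07505.
\bibitem{LM} S. Luckhaus, L. Mugnai, On a mesoscopic many-body Hamiltonian describing elastic shears and dislocations, Contin. Mech. Thermodyn. 22 (2010).
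\bibitem{LW} S. Luckhaus, J. Wohlgemuth, Study of a model for reference-free plasticity, arXiv:1408.1355.
\bibitem{MBM} J. W. Matthews, A. E. Blakeslee, S. Mader, Use of misfit strain to remove dislocations from epitaxial thin films, Thin Solid Films 33 (1976).
\bibitem{MP} S. M\"uller, M. Palombaro, Derivation of a rod theory for biphase materials with dislocations at the interface, Calc. Var. Partial Differential Equations 48 (2013).
\bibitem{OT} C. Ortner, F. Theil, Justification of the Cauchy--Born approximation of elastodynamics, Arch. Ration. Mech. Anal. 207 (2013).
\bibitem{PPS} D. Parise, A. Pigati, D. Stern, Convergence of the self-dual $U(1)$-Yang--Mills--Higgs energies to the $(n-2)$-area functional, arXiv:2103.14615.
\bibitem{Pitts} J. T. Pitts, Existence and Regularity of Minimal Surfaces on Riemannian Manifolds, Princeton University Press, 1981.
\bibitem{Pohl} W. F. Pohl, Some integral formulas for space curves and their generalization, Amer. J. Math. 90 (1968).
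\bibitem{San} E. Sandier, Lower bounds for the energy of unit vector fields and applications, J. Funct. Anal. 152 (1998).
\bibitem{Tr} O. Trushin et al., Minimum energy path for the nucleation of misfit dislocations in Ge/Si(001) heteroepitaxy, arXiv:1507.08127.
\end{thebibliography}
\end{document}
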